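\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ec}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ub}{\bar u}
\newcommand{\ut}{\tilde u}
\newcommand{\Ut}{\tilde U}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[One forced mode suffices]{One forced mode suffices: uniform mixing and the small mass limit for the stochastic cubic wave equation on a bounded domain}
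\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the damped cubic wave equation on a smooth bounded domain in dimension 2 or 3, driven by finitely many Brownian motions with analytic profiles. We prove that if the profiles have no local Euclidean symmetry, then the equation mixes exponentially fast in the energy norm, uniformly over any bounded range of masses, zero included. No lower bound on the number of forced directions is needed. In particular, on every domain without symmetry it is enough to force the first Dirichlet mode, however many modes are unstable. For noise that does not vanish inside the domain, we show that symmetry is the only obstruction to mixing toward a nondegenerate invariant measure. As a consequence, the Smoluchowski--Kramers approximation holds for the invariant measures, and for the laws of the solutions uniformly in time, at an algebraic rate in the mass.
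\end{abstract}

\maketitle

\section{Introduction}

Fix a bounded connected open set $\Oc\subset\R^d$, $d\in\{2,3\}$, with $C^\infty$ boundary, and a number $a\in\R$. This paper concerns the equation
\begin{equation}\label{eq:wave}
m\,\partial_{tt}u+\partial_tu=\Delta u+au-u^3+\sum_{j=1}^nq_j(x)\,\partial_tw_j(t),\qquad u|_{\partial\Oc}=0,
\end{equation}
where $m\ge0$ is the mass and $w=(w_1,\dots,w_n)$ is a standard Brownian motion.

At $m=0$, \eqref{eq:wave} is the stochastic Allen--Cahn equation. Convergence as $m\to0$ on bounded time intervals goes back to Cerrai and Freidlin \cite{CF1,CF2}. Cerrai and Glatt-Holtz \cite{CGH} obtained convergence of invariant measures, for Lipschitz nonlinearities when $d\ge2$. Nguyen \cite{N} treated nonlinearities of growth $|u|^\lambda$, $\lambda<2$, in dimensions 2 and 3. He proved exponential mixing uniformly for small $m$, and deduced that the approximation is valid on $[0,\infty)$. His theorem requires the noise to act on every mode that the nonlinearity can destabilize. For \eqref{eq:wave} the number of such modes grows like $a^{d/2}$. Earlier results at fixed mass similarly assume strong dissipativity \cite{BDP} or many forced modes \cite{M}.

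One would like to know whether the nonlinearity itself spreads the randomness, so that a fixed small number of forced directions is enough. For parabolic equations this is the theory of Hairer and Mattingly \cite{HM06,HM11}; see \cite{KNS,LWXZZ} for bounded noise and \cite{LXZ} for localized white noise in dimension one. For white-forced wave equations, the closest result is that of Liu and Lu \cite{LL}. They prove exponential mixing on $\mathbb T^3$, at fixed mass and with $a=0$, provided that the odd products of the $q_j$ span a dense subspace. Their construction uses four profiles, or seven Fourier modes. Saturation on compact manifolds is studied in \cite{BDPa}. A single profile never satisfies the condition of \cite{LL}, because its powers are constant on its level sets.

Our main result replaces both kinds of hypothesis by a geometric one. Suppose that $q=(q_1,\dots,q_n)$ is analytic in $\Oc$, as is the case when finitely many eigenmodes are forced. \emph{If no nontrivial Euclidean isometry preserves $q$ up to sign on an open set, then \eqref{eq:wave} is exponentially mixing, uniformly in $m\in[0,M]$, for every $a$ and $M$} (Theorem~\ref{thm:mix}). If $q$ has no zero in $\Oc$, or if $\partial\Oc$ is nowhere analytic, only isometries of $\Oc$ itself matter, and the condition is sharp (Theorem~\ref{thm:sharp}). Thus an arbitrarily weak noise on the first eigenfunction suffices on every domain without symmetry. The small mass limit on $[0,\infty)$ follows, with a rate (Theorem~\ref{thm:mass}).

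We use the weak Harris theorem of \cite{HMS}, as in \cite{N}. From \cite{LL} we take the idea of measuring differences in a weak norm and cancelling their compact part by a shift of the noise. Three further ingredients are needed.

The first is a verification of H\"ormander's condition that uses the Laplacian. The brackets containing $\Delta$ depend on the solution, but two of them can be combined so that this dependence cancels (Proposition~\ref{prop:dense}). The controlled directions then form a module over an algebra that is closed under $(k,k')\mapsto\nabla k\cdot\nabla k'$. In dimensions 2 and 3 this algebra separates almost all points unless $q$ has a local symmetry (Proposition~\ref{prop:rigid}). Related algebras appear in bilinear control \cite{DN} and in the theory of Riemannian foliations \cite{MR}.

The second ingredient addresses the fact that these brackets require $H^3$ solutions, while the wave equation does not smooth. We construct Lyapunov functions whose sublevel sets lie as close to a ball of $H^3\times H^2$ as we wish, with no loss in the constants (Lemma~\ref{lem:yosida}).

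The third is a Lyapunov functional that controls the separation of trajectories at cubic growth, uniformly in $m$ (Lemmas~\ref{lem:lyap} and~\ref{lem:growth}). It allows us to go beyond the range $\lambda<2$ of \cite{N}.

Section~\ref{sec:results} contains the assumptions and the statements. Section~\ref{sec:apriori} is devoted to a priori estimates, Section~\ref{sec:erg} to ergodicity, and Section~\ref{sec:mass} to the small mass limit. Appendix~\ref{app:lin} treats the linear equation. Appendix~\ref{app:aux} contains a lemma on Brownian paths and the geometric results.

\section{Assumptions and main results}\label{sec:results}

\subsection{Functional setting}
Write $H=L^2(\Oc)$, with norm $\|\cdot\|$ and inner product $\la\cdot,\cdot\ra$. Let $A=-\Delta$ with Dirichlet conditions. Let $e_1>0,e_2,\dots$ be its eigenfunctions, and $P_N$ the projection onto the first $N$ of them. Put $H^s=\mathrm{Dom}(A^{s/2})$, with norm $\|\cdot\|_s$, and $\Hc^s=H^s\times H^{s-1}$, with norm $|\cdot|_s$. We set
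\[
f(u)=au-u^3,\qquad L_m=m\partial_t^2+\partial_t+A,\qquad [\rho]=(\rho,\sqrt m\,\rho'),
\]
where a prime on a function of time denotes $\partial_t$.

The state of \eqref{eq:wave} is $U_t=[u](t)\in\Hc^1$, so that $|U_t|_1^2=\|\nabla u\|^2+m\|\partial_tu\|^2$. For $m=0$ the phase space is $H^1\times\{0\}$, and the second component of an initial datum is discarded. We write $U_t=\Phi^m_t(U,w)$ for the solution starting from $U$, and $P^m_t$ for the Markov semigroup. The projection onto the first component is $\pi_1$.

For a cost $\mathsf d$, let $\W_{\mathsf d}(\mu,\nu)=\inf\E\,\mathsf d(X,Y)$, the infimum being over $X\sim\mu$, $Y\sim\nu$. The costs $1\wedge|U-\Ut|_1$ and $1\wedge\|u-\ut\|$ give complete metrics, denoted by $\W_{\Hc^1}$ and $\W_H$.

\subsection{Main assumptions}
The following assumption is in force throughout.

\begin{assumption}\label{as:reg}
Each $q_j$ belongs to $H^4=\mathrm{Dom}(A^2)$ and is real analytic in $\Oc$, and $q_1\not\equiv0$.
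\end{assumption}

Finite linear combinations of eigenfunctions qualify. No analyticity is required at the boundary.

A \emph{local symmetry} is a Euclidean isometry $\sigma\ne\mathrm{id}$ such that, for some $\epsilon\in\{\pm1\}$, the identity $q\circ\sigma=\epsilon q$ holds on a nonempty open subset of $\Oc\cap\sigma^{-1}\Oc$. The sign is the same for all components of $q$. If also $\sigma\Oc=\Oc$, we call $\sigma$ a \emph{symmetry}; the identity then holds on all of $\Oc$ by analyticity.

\begin{assumption}\label{as:sym}
There is no local symmetry.
\end{assumption}

\subsection{Uniform geometric ergodicity}

\begin{theorem}\label{thm:mix}
Let Assumptions~\ref{as:reg} and~\ref{as:sym} hold, and let $M\ge1$. For each $m\in[0,M]$, equation \eqref{eq:wave} has exactly one invariant probability measure $\nu^m$. There are $C,c>0$, independent of $m$, such that
\begin{equation}\label{eq:mix}
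\W_{\Hc^1}\big(P_t^m(U,\cdot),\nu^m\big)\le C(1+|U|_1)e^{-ct}
\end{equation}
for all initial states $U$ and all $t\ge0$. Moreover, $\sup_{m\le M}\int|U|_3^p\,\nu^m(dU)<\infty$ for all $p\ge1$, and the law of $P_Nu$ under $\nu^m$ has a Lebesgue density for every $N$.
\end{theorem}

In two broad situations, the hypothesis can be read off from the isometry group of $\Oc$ and cannot be weakened.

\begin{theorem}\label{thm:sharp}
Let Assumption~\ref{as:reg} hold. Suppose that $q(x)\neq0$ for all $x\in\Oc$, or that no nonempty open part of $\partial\Oc$ is a real analytic hypersurface. Then the following are equivalent.

1. There is no symmetry.

2. The conclusions of Theorem~\ref{thm:mix} hold.

3. For some $m\ge0$, the law of $P_Nu$ has a density for every $N$ under every invariant probability measure.
\end{theorem}

\begin{remark}
If $\Oc$ has no nontrivial isometry, Theorem~\ref{thm:sharp} applies to $n=1$ and $q_1=\kappa e_1$, for any $\kappa\ne0$. If in addition $\partial\Oc$ is nowhere analytic, it applies to every noise satisfying Assumption~\ref{as:reg}, in particular to any single eigenmode. On an arbitrary domain one Brownian motion still suffices: take $q_1=e_1^5\exp(P)$, where $P$ is a polynomial invariant under no nontrivial isometry.

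We do not decide whether the invariant measure is unique when a symmetry is present. Nor do we treat noise that has a local symmetry but no symmetry.
\end{remark}

\subsection{Small mass limits}

\begin{theorem}\label{thm:mass}
Let Assumptions~\ref{as:reg} and~\ref{as:sym} hold. There is $\theta>0$ such that, for all $m\in(0,1]$, $R>0$ and $|U|_1\le R$,
\[
\W_H(\pi_1\nu^m,\pi_1\nu^0)\le Cm^\theta,\qquad
\sup_{t\ge0}\W_H\big(\pi_1P^m_t(U,\cdot),\pi_1P^0_t(U,\cdot)\big)\le C_R\,m^\theta .
\]
\end{theorem}

\section{A priori moment estimates}\label{sec:apriori}

From now on $m\in[0,M]$. Constants may depend on $\Oc,a,q,M$, but never on $m$. Assumption~\ref{as:sym} is not used in this section. We abbreviate $L^p(0,T;X)$ to $L^pX$, and write $|\cdot|_\infty$ for the supremum norm of a path.

For a continuous path $w$ with $w(0)=0$, let $z$ solve $mz'+z=w$, $z(0)=0$. Put $Z=\sum_jq_jz_j$ and $\zeta=\sqrt m\,z'$, with $\zeta=0$ if $m=0$. Then $|z|_\infty\le|w|_\infty$. When $w$ is Brownian, the components of $\zeta(t)$ are centered Gaussian variables of variance at most $\frac12$. In terms of $\ub=u-Z$, equation \eqref{eq:wave} reads
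\begin{equation}\label{eq:ubar}
L_m\ub=f(\ub+Z)-AZ,\qquad[\ub](0)=U .
\end{equation}
Define $\Ec(U)=|U|_1^2+\|u\|_{L^4}^4$ and $\bar E=\frac12|[\ub]|_1^2+\frac14\|\ub\|_{L^4}^4$.

\begin{lemma}\label{lem:path}
1. Equation \eqref{eq:ubar} has a unique global solution with $[\ub]\in C([0,\infty);\Hc^1)$. It depends continuously on $U$ and smoothly on $w$, and
\begin{equation}\label{eq:Ebar}
\bar E'\le C(1+|z|)^6(1+\|\ub\|_{L^4}^4).
\end{equation}

2. Let $m_k\in[0,M]$, let $U_k$ be bounded in $\Hc^1$, and let $z_k$ be uniformly bounded on $[0,T]$. Then $\ub_k$ is bounded in $L^\infty H^1$ and precompact in $L^pL^6$ for all $p<\infty$. If $m_k\to m$, $U_k\rightharpoonup U$ and $w_k\to w$ uniformly, then $u_k\to u$ in $L^pL^6$.
\end{lemma}

\begin{proof}
The map $f:H^1\to H$ is a continuous polynomial, so Lemma~\ref{lem:lin} and the contraction principle give the local theory. We have $\bar E'=-\|\ub'\|^2+\la\ub^3+f(\ub+Z)-AZ,\ub'\ra$. The first entry of this product is at most quadratic in $\ub$. This gives \eqref{eq:Ebar}, and hence global existence.

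In part 2, \eqref{eq:Ebar} and Lemma~\ref{lem:lin} bound $\ub_k$ in $L^\infty H^1\cap L^4L^{20/3}$ and $\ub_k'$ in $L^2H$. Thus $\ub_k$ is precompact in $C([0,T];H)$ and, by interpolation, in $L^pL^6$. Under the last hypothesis $z_k\to z$ uniformly, and Lemma~\ref{lem:lin}, part 3, shows that every limit point solves \eqref{eq:ubar}.
\end{proof}

Trajectories can separate quickly only where $|u|\gtrsim m^{-1/2}$. To measure this region, fix a smooth odd function $\gamma$ with $0\le\gamma'\le1$, $\gamma=0$ on $[0,\frac18]$, and $\gamma'=1$ on $[\frac14,\infty)$. Put
\[
\gamma_m(u)=m^{-1/2}\gamma(\sqrt m\,u),\qquad D_m(u)=m^{-1/2}\int_\Oc\gamma'(\sqrt m\,u)|\nabla u|^2dx,\qquad D_0=0 .
\]

\begin{lemma}\label{lem:lyap}
There is a continuous function $F=F_m$, with $1\le F\le C(1+\Ec)$, such that
\[
dF(U_t)\le\big(C-\Ec(U_t)-D_m(u(t))\big)dt+d\mathcal M_t,\qquad d\la\mathcal M\ra_t\le C(1+\Ec(U_t))\,dt,
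\]
where $\mathcal M$ is a continuous local martingale.
\end{lemma}

\begin{proof}
For $m=0$ take $F=1+\|u\|^2$. Let $m>0$, $v=u'$, $W=\sum_jq_jw_j$, $\varsigma=\sum_j\|q_j\|^2$ and $E=\frac12|U|_1^2+\frac14\|u\|_{L^4}^4$. The energy identity is
\[
dE=\Big(-\|v\|^2+a\la u,v\ra+\frac{\varsigma}{2m}\Big)dt+\la v,dW\ra .
\]
We combine three functionals.

The first is the one used in \cite{CGH,N}, namely $F_1=2mE+m\la u,v\ra+\frac12\|u\|^2\ge0$. Its drift is $-\Ec+a\la u,u+2mv\ra+\varsigma\le-\frac12\Ec+C$. Its martingale differential is $\la u+2mv,dW\ra$.

The second removes the singular term $\varsigma/2m$. Let $\Pi$ be the orthogonal projection in $H$ onto the span of the $q_j$, and set
\[
k=\tfrac m2\|\Pi v\|^2,\qquad\psi=\frac{\sqrt m\,k}{1+\sqrt m\,k},\qquad F_2=\sqrt m\,E-\log(1+\sqrt m\,k)+2 .
\]
Since $k\le E$, we have $F_2\ge1+\frac12\sqrt mE$. Also
\[
dk=\Big(-\frac{2k}m+\frac\varsigma{2m}+\la f(u)-Au,\Pi v\ra\Big)dt+\la v,dW\ra .
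\]
So $F_2$ has martingale differential $\sqrt m\,\psi\la v,dW\ra$ and drift
\begin{align*}
&-\sqrt m\|(I-\Pi)v\|^2+a\sqrt m\la u,v\ra+m^{-1/2}\psi\,(\tfrac\varsigma2-2k)\\
&\qquad+\sqrt m(1-\psi)\la Au-f(u),\Pi v\ra+\tfrac m2(1-\psi)^2\sum_j\la v,q_j\ra^2 .
\end{align*}
We have $m^{-1/2}\psi=(1-\psi)k$. Since $\Pi$ has finite rank,
\[
\sqrt m\,|\la Au-f(u),\Pi v\ra|\le C\sqrt k\,(1+\|u\|_{L^4}^3)\le k^2+C(1+\Ec).
\]
Hence the drift of $F_2$ is at most $-J+C(1+\Ec)$, where
\[
J=\sqrt m\,\|(I-\Pi)v\|^2+(1-\psi)k^2 .
\]

The third is
\[
F_3=m^{-1/2}\Big(m\la\gamma_m(u),v\ra+\int_\Oc\int_0^{u(x)}\gamma_m(r)\,dr\,dx\Big).
\]
Let $B=\{x:|u(x)|>1/(8\sqrt m)\}$. Then $|\gamma_m(u)|\le|u|\mathbf 1_B\le8\sqrt m\,u^2$ and $|B|\le C\min(1,m^2\|u\|_{L^4}^4)$. It follows that $|F_3|\le C\sqrt mE$, and that the martingale differential $m^{-1/2}\la\gamma_m(u),dW\ra$ has quadratic variation at most $C\Ec\,dt$. The drift of $F_3$ is
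\[
-D_m(u)+m^{-1/2}\la\gamma_m(u),f(u)\ra+\sqrt m\int_\Oc\gamma'(\sqrt m\,u)v^2dx .
\]
The middle term is at most $C\Ec$, because $\gamma_m(u)u^3\ge0$. The last term is at most $2\sqrt m\|(I-\Pi)v\|^2+Cm^{-1/2}k|B|$, and
\[
m^{-1/2}k=m^{-1/2}\psi k+m^{-1/2}(1-\psi)k\le(1-\psi)k^2+m^{-1}.
\]
So the drift of $F_3$ is at most $-D_m(u)+CJ+C\Ec$.

Take $F=K_1F_1+K_2F_2+F_3$, choosing first $K_2$ and then $K_1$ large.
\end{proof}

Let $X_0=1+\sup_{[0,1]}(|w|+\bar E)$. Let $X_t$ be the same quantity for the equation restarted from $U_t$ with the noise $w(t+\cdot)-w(t)$.

\begin{corollary}\label{cor:mom}
There are $\beta_0,c>0$ such that, for $0<\beta\le\beta_0$, $p\ge1$ and $t\ge0$,
\begin{align}
\E e^{\beta F(U_t)}&\le C\exp\big(\beta e^{-ct}F(U)\big),\label{eq:m1}\\
\E\exp\Big(\beta\int_0^t(D_m+\tfrac12\Ec)\,ds\Big)&\le e^{\beta F(U)+C\beta t},\label{eq:m2}\\
\|\Ec(U_{t+1})\|_{L^p(\Omega)}&\le C_{p,\beta}\exp\big(\beta e^{-ct}F(U)\big),\label{eq:m3}\\
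\|\Ec(U_t)\|_{L^p(\Omega)}+\|X_t\|_{L^p(\Omega)}&\le C_{p,\beta}(1+\Ec(U))e^{\beta F(U)}.\label{eq:m4}
\end{align}
\end{corollary}

\begin{proof}
For small $\beta$ we have $\frac12\beta^2d\la\mathcal M\ra\le\frac12\beta(1+\Ec)dt$. Since $\exp(\beta\mathcal M-\frac12\beta^2\la\mathcal M\ra)$ is a supermartingale, \eqref{eq:m2} follows. The same argument applied to $s\mapsto e^{c(s-t)}F(U_s)$, with $cF\le\frac12(1+\Ec)$, gives \eqref{eq:m1}.

Each of $\bar E(t)$ and $\Ec(U_t)$ is bounded by a constant times the other, plus $C(1+|z|^4+|\zeta|^2)$. By \eqref{eq:Ebar}, for $0\le s\le t\le1$,
\[
\bar E(t)\le\bar E(s)+C\big(1+\sup_{[0,1]}|w|\big)^{10}\Big(1+\int_0^1\Ec(U_r)\,dr\Big).
\]
By \eqref{eq:m2}, every $L^p(\Omega)$ norm of the last term is at most $C_{p,\beta}e^{\beta F(U)}$. Taking $t=1$ and averaging over $s$ gives \eqref{eq:m3} at $t=0$. Taking $s=0$ gives the bound in \eqref{eq:m4} for $X_0$, and for $\Ec(U_t)$ with $t\le1$. The general case follows from the Markov property and \eqref{eq:m1}, applied with a smaller $\beta$.
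\end{proof}

\begin{lemma}\label{lem:growth}
For a suitable $C$, define
\[
\Gamma_T(U,w)=C\exp\Big(C\int_0^T(1+D_m(u))\,dt\Big)\Big(1+\int_0^T\|u\|_1^4\,dt\Big)^{1/2}.
\]
Then $|\Phi^m_T(U,w)-\Phi^m_T(\Ut,w)|_0\le\Gamma_T(U,w)\,\Gamma_T(\Ut,w)\,|U-\Ut|_0$.
\end{lemma}

\begin{proof}
The difference $\rho=u-\ut$ solves $L_m\rho=(a-b)\rho$, where $0\le b=u^2+u\ut+\ut^2\le\frac32(u^2+\ut^2)$. For $m=0$ the claim follows from $b\ge0$. For $m>0$ we estimate the adjoint equation.

Let $L_m\phi=(a-b)\phi$ with data in $\Hc^1$, and let $\Psi$ be as in \eqref{eq:Psi}. Split $b=b_1+b_2$, with $b_1=\min(b,1/m)$. Pointwise,
\[
-b_1(\phi^2+2m\phi\phi')\le m^2b_1\phi'^2\le m\phi'^2 .
\]
Moreover,
\[
2m|\la b_2\phi,\phi'\ra|\le Cm\|b_2\|_{L^3}\|\phi\|_1\|\phi'\|\le Cm^{-1/2}\|b_2\|_{L^3}\Psi(\phi).
\]
Since $(x^2-\frac13)_+\le4\gamma(x)^2$, we have $b_2\le6(\gamma_m(u)^2+\gamma_m(\ut)^2)$. Sobolev's inequality then gives $m^{-1/2}\|b_2\|_{L^3}\le C(D_m(u)+D_m(\ut))$. By \eqref{eq:Psi'},
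\[
\Psi(\phi)'\le C\big(1+D_m(u)+D_m(\ut)\big)\Psi(\phi).
\]
Apply this backward in time to the solution of \eqref{eq:adj} on $[0,t]$ with $\phi(t)=0$ and $m\phi'(t)=-\rho(t)$. The duality formula \eqref{eq:dual} yields
\[
\|\rho(t)\|\le C\exp\Big(C\int_0^t\big(1+D_m(u)+D_m(\ut)\big)ds\Big)|U-\Ut|_0 .
\]
To conclude, use Lemma~\ref{lem:lin}, part 1, with $s=0$ and $\|b\rho\|_{-1}\le C\|b\|_{L^3}\|\rho\|$.
\end{proof}

For $\delta\in(0,1]$ let $A_\delta=A(1+\delta A)^{-1}$. With the norm $|\cdot|_{1,*}$ of Lemma~\ref{lem:lin}, put
\[
n_\delta(U)=|A_\delta U|_{1,*}^{1/10}.
\]
This function is continuous on $\Hc^1$. In the decomposition
\begin{equation}\label{eq:split}
U=(1+\delta A)^{-1}U+\delta A_\delta U,
\end{equation}
the first term has $\Hc^3$ norm at most $Cn_\delta(U)^{10}$, and the second has $\Hc^1$ norm at most $C\delta\, n_\delta(U)^{10}$.

\begin{lemma}\label{lem:yosida}
For $p\ge1$, $\beta>0$ and $t\ge0$, and with constants independent of $\delta$,
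\begin{equation}\label{eq:ndelta}
\|n_\delta(U_t)\|_{L^p(\Omega)}\le Ce^{-ct}n_\delta(U)+C_{p,\beta}(1+\Ec(U))^{15}e^{\beta F(U)}.
\end{equation}
If $U\in\Hc^3$, then $[\ub]\in C([0,T];\Hc^3)$ and $\ub'\in L^2H^2$ for every continuous $w$.
\end{lemma}

\begin{proof}
Let $r=20/3$ and $g=(1+\delta A)^{-1}u$. Then $Ag=A_\delta u$, $u-g=\delta A_\delta u$ and $\|g\|_{L^r}\le\|u\|_{L^r}$. Note that $\frac2r+\frac15=\frac12$. H\"older's inequality and the Gagliardo--Nirenberg inequality $\|\nabla g\|^2_{L^{40/7}}\le C\|g\|_{L^r}\|Ag\|_{L^5}$ give
\[
\|A_\delta f(u)\|\le\|Af(g)\|+\delta^{-1}\|f(u)-f(g)\|\le C(1+\|u\|_{L^r}^2)\|A_\delta u\|_{L^5}.
\]
Since $H^{9/10}\subset L^5$ and $\|A_\delta u\|_{-1}\le\|u\|_1$, interpolation gives
\[
\|A_\delta u\|_{L^5}\le C\|u\|_1^{1/20}\|A_\delta u\|_1^{19/20}.
\]
Apply $A_\delta$ to \eqref{eq:ubar}. By Lemma~\ref{lem:lin}, part 1, the function $y=1+|A_\delta[\ub]|_{1,*}^2$ satisfies
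\[
y'\le-cy+C\Xi\,y^{19/20},\qquad\Xi=(1+|z|)^2(1+\|u\|_1)(1+\|u\|_{L^r}^4).
\]
Hence $(y^{1/20})'\le-cy^{1/20}+C\Xi$. On $[0,1]$ the right side of \eqref{eq:ubar} has $H$ norm at most $CX_0^3$. So Lemma~\ref{lem:lin}, part 2, gives $\int_0^1\Xi\,dt\le CX_0^{15}$. By the subadditivity of $x\mapsto x^{1/10}$,
\[
n_\delta(U_t)\le e^{-ct}n_\delta(U)+CX_0^{15}+C|\zeta(t)|,\qquad t\le1 .
\]
Iterating this and using \eqref{eq:m4} proves \eqref{eq:ndelta}.

If $U\in\Hc^3$, letting $\delta\to0$ in the pathwise bound gives $[\ub]\in L^\infty\Hc^3$. The right side of \eqref{eq:ubar} then lies in $L^\infty H^2$, and Lemma~\ref{lem:lin}, part 1, applies with $s=3$.
\end{proof}

Fix $\beta=\beta_0/32$, and define the weights
\[
\Theta=(1+\Ec)^{60}e^{\beta F},\qquad V_\delta=(1+n_\delta)\,\Theta .
\]

\begin{corollary}\label{cor:weight}
There are positive $T_0,\alpha_0,c_1,C_1$, independent of $\delta$, such that for $T\ge T_0$ and $0<\alpha\le\alpha_0$,
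\begin{align}
\|V_\delta(U_T)\|_{L^8(\Omega)}&\le C_1\Theta(U)^{1/2}\big(1+e^{-c_1T}n_\delta(U)\big),\label{eq:V}\\
\|\Gamma_T(U,w)^\alpha\|_{L^8(\Omega)}&\le C_1e^{C_1\alpha T}\Theta(U)^{1/4}.\label{eq:Gam}
\end{align}
\end{corollary}

\begin{proof}
By \eqref{eq:m1} and \eqref{eq:m3},
\begin{equation}\label{eq:Theta}
\|\Theta(U_{t+1})\|_{L^{16}(\Omega)}\le C\exp\big(2\beta e^{-ct}F(U)\big).
\end{equation}
For large $t$ this is at most $C\Theta(U)^{1/4}$. By \eqref{eq:ndelta}, $\|1+n_\delta(U_T)\|_{L^{16}(\Omega)}\le C\Theta(U)^{1/4}(1+e^{-cT}n_\delta(U))$. H\"older's inequality gives \eqref{eq:V}. Estimate \eqref{eq:Gam} follows in the same way from \eqref{eq:m4} and from \eqref{eq:m2} with an exponent proportional to $\alpha$.
\end{proof}

\section{Uniform geometric ergodicity of \eqref{eq:wave}}\label{sec:erg}

We show in Section~\ref{sec:irr} that the origin can be approached from any state. In Section~\ref{sec:hypo} we show that a small shift of the noise brings nearby solutions closer. These facts are combined in Section~\ref{sec:proof}. A \emph{control} is a smooth function $h:[0,T]\to\R^n$ with $h(0)=0$, and $\|h\|_{CM}=\|h'\|_{L^2(0,T)}$. We write $p=q_1$, which is nonzero almost everywhere by analyticity.

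\subsection{Irreducibility}\label{sec:irr}
For large $a$ the origin is unstable. We stabilize it by fast oscillation, as for Kapitza's pendulum; compare the relaxed controls of \cite{AS}.

\begin{proposition}\label{prop:irr}
For $R,\eps>0$ there is $T_1$ such that, for every $T\ge T_1$,
\[
\inf_{m\le M}\ \inf_{|U|_1\le R}\P\big(|U_T|_1\le\eps\big)>0 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the averaged equation.} Since $H^1\subset H$ is compact and $p\ne0$ a.e., there is $\mu>0$ such that $a\|g\|^2\le\frac12\|g\|_1^2+\mu\|pg\|^2$ for all $g\in H^1$. Consider
\begin{equation}\label{eq:avg}
L_my=f(y)-\mu p^2y,\qquad|[y](0)|_1\le R .
\end{equation}
Its energy $E_\mu=\frac12|[y]|_1^2+\frac12\int(\mu p^2-a)y^2+\frac14\int y^4$ is at least $\frac14|[y]|_1^2$, and $E_\mu'=-\|y'\|^2$. Testing \eqref{eq:avg} with $y$ gives $\int_0^TE_\mu\,dt\le C_R$. As $E_\mu$ decreases, $|[y](T)|_1^2\le C_R/T$. With $C_0,c_0$ from Lemma~\ref{lem:lin}, choose $T_1$ such that
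\[
(C_R/T_1)^{1/2}+2C_0e^{-c_0T_1}R<\eps/2,
\]
and fix $T\ge T_1$.

\emph{Step 2: averaging.} Let $z^k(t)=(K\sin^3(2\pi kt/T),0,\dots,0)$, where $\frac{15}{16}K^2=\mu$. Put $w^{k,m}=z^k+m(z^k)'$. We claim that there are $k$ and $r>0$ such that $|[\ub](T)|_1\le\eps/2$ whenever $m\le M$, $|U|_1\le R$ and $|w-w^{k,m}|_\infty\le r$.

Otherwise, for each $k$ there is a counterexample $(m_k,U_k,w_k)$ with $r=1/k$. The corresponding $z_k$ equals $z^k+O(1/k)$. By Lemma~\ref{lem:path}, along a subsequence $m_k\to m$, $U_k\rightharpoonup U$, and $\ub_k\to y$ in $L^6L^6$.

The forcing $f(\ub_k+Z_k)-AZ_k$ is a finite sum of bounded scalar functions of time multiplied by sequences that converge in $L^2H$. Its high modes are therefore uniformly small in $L^2H$. Its weak limit is $f(y)-\mu p^2y$, because $\sin^3$, $\sin^6$ and $\sin^9$ have means $0$, $\frac5{16}$ and $0$. By Lemma~\ref{lem:lin}, part 3, $y$ solves \eqref{eq:avg} and
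\[
[\ub_k](T)-S_{m_k}(T)U_k\to[y](T)-S_m(T)U\quad\text{in }\Hc^1 .
\]
Hence $\limsup|[\ub_k](T)|_1<\eps/2$, a contradiction.

\emph{Step 3: probability.} Both $z^k$ and $(z^k)'$ vanish at $T$. So, after decreasing $r$, we have $|U_T|_1\le\eps$ whenever $w-w^{k,m}$ belongs to the symmetric convex set
\[
\mathcal C_m=\{w:\ |w|_\infty\le r,\ \max_j|\zeta_j(T)|\le r\}.
\]
By the Khatri--\v Sid\'ak inequality, $\P(\mathcal C_m)\ge\P(|w|_\infty\le r)\prod_j\P(|\zeta_j(T)|\le r)$, which is bounded below uniformly in $m$. By the Cameron--Martin formula and symmetry, $\P(w^{k,m}+\mathcal C_m)\ge\exp(-\frac12\|w^{k,m}\|_{CM}^2)\P(\mathcal C_m)$. See \cite{B} for both facts. Finally, $\|w^{k,m}\|_{CM}$ is bounded for $m\le M$.
\end{proof}

\subsection{Hypoellipticity and asymptotic coupling}\label{sec:hypo}
Let $\Omega_T$ be the set of paths defined in Appendix~\ref{app:aux}. It has full Wiener measure, and it does not depend on $m$ or $U$. Given a solution $u$ and a control $h$, put $\mathcal Dh=[\rho](T)$, where
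\[
L_m\rho=(a-3u^2)\rho+q\cdot h',\qquad[\rho](0)=0 .
\]
This is the derivative of $\Phi_T^m(U,\cdot)$ at $w$ in the direction $h$. Assumption~\ref{as:sym} enters only through the first of the next two results.

\begin{proposition}\label{prop:dense}
Let Assumption~\ref{as:sym} hold. If $U\in\Hc^3$ and $w\in\Omega_T$, then the range of $\mathcal D$ is dense in $\Hc^0$, or in $H\times\{0\}$ when $m=0$.
\end{proposition}

\begin{proposition}\label{prop:shift}
Let Assumption~\ref{as:sym} hold. Fix $T,R>0$ and a compact set $\mathcal K\subset\Omega_T$. There are $\delta,r\in(0,1]$ and $\Lambda>0$ with the following property. Suppose that $m\le M$, $w\in\mathcal K$, $V_\delta(U)\le R$, $V_\delta(\Ut)\le R$ and $0<\eps=|U-\Ut|_0\le r$. Then there is a control $h$ with $\|h\|_{CM}\le\Lambda\eps$ such that
\begin{equation}\label{eq:shift}
|\Phi_T^m(\Ut,\hat w+h)-\Phi^m_T(U,\hat w)|_0\le2C_0e^{-c_0T}\eps\qquad\text{whenever }|\hat w-w|_\infty\le r .
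\end{equation}
\end{proposition}

We first deduce the second proposition from the first.

\begin{proof}[Proof of Proposition~\ref{prop:shift}]
Suppose that, for every $k$, the statement with $\delta=r=1/k$ and $\Lambda=k$ fails at some $(m_k,w_k,U_k,\Ut_k)$. By \eqref{eq:split}, along a subsequence both $U_k$ and $\Ut_k$ converge in $\Hc^1$ to some $U\in\Hc^3$. We may also assume that $m_k\to m$, that $w_k\to w\in\mathcal K$, and that $\xi_k=(\Ut_k-U_k)/\eps_k\rightharpoonup\xi$ in $\Hc^0$.

Let $u$ be the solution corresponding to $(m,U,w)$. For a control $h$, let $\rho$ solve
\begin{equation}\label{eq:rho}
L_m\rho=(a-3u^2)\rho+q\cdot h',\qquad[\rho](0)=\xi .
\end{equation}
By Proposition~\ref{prop:dense}, we can fix $h$ so that $|[\rho](T)-S_m(T)\xi|_0\le\frac12C_0e^{-c_0T}$. For large $k$ the control $\eps_kh$ satisfies the required norm bound. Hence it violates \eqref{eq:shift} at some $\hat w_k$, and $\hat w_k\to w$.

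Let $u_k$ and $\ut_k$ be the solutions corresponding to $(m_k,U_k,\hat w_k)$ and $(m_k,\Ut_k,\hat w_k+\eps_kh)$. Then $\rho_k=(\ut_k-u_k)/\eps_k$ solves
\[
L_{m_k}\rho_k=G_k:=(a-b_k)\rho_k+q\cdot h',\qquad b_k=u_k^2+u_k\ut_k+\ut_k^2 .
\]
By Lemma~\ref{lem:path}, $b_k$ is bounded in $L^\infty L^3$ and tends to $3u^2$ in $L^2L^3$. By Lemma~\ref{lem:lin} and Gronwall's inequality, $\rho_k$ is bounded in $L^\infty H$ and $G_k$ is bounded in $L^\infty H^{-1}$. Pass to a subsequence along which $G_k$ converges weakly-$*$. Then $\rho_k(t)$ converges weakly in $H$ for each $t$, by Lemma~\ref{lem:lin}, part 3.

Multiplication by the bounded function $a-3u(t)^2$ is compact from $H$ to $H^{-1}$. So, by dominated convergence, $G_k$ converges strongly in $L^2H^{-1}$, and the limit of $\rho_k$ is the unique solution of \eqref{eq:rho}. Lemma~\ref{lem:lin}, part 3, now gives
\[
[\rho_k](T)-S_{m_k}(T)\xi_k\to[\rho](T)-S_m(T)\xi\quad\text{in }\Hc^0 .
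\]
Thus $\limsup|[\rho_k](T)|_0\le\frac32C_0e^{-c_0T}$. This contradicts the choice of $\hat w_k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
Suppose that $(\psi_1,\psi_2)\in H\times H^1$ annihilates the range, with $\psi_2=0$ if $m=0$. Let $\phi$ solve
\begin{equation}\label{eq:phi}
m\phi''-\phi'+A\phi+(3u^2-a)\phi=0,\qquad(\phi-m\phi')(T)=\psi_1,\quad\sqrt m\,\phi(T)=\psi_2 .
\end{equation}
By \eqref{eq:dual}, every $q_j$ belongs to the closed subspace
\[
\mathcal N=\{g\in H:\ \la\phi(t),g\ra=0\text{ for all }t\in[0,T]\}.
\]
We must show that $\phi=0$.

\emph{Step 0: time regularity.} Call a scalar function on $[0,T]$ \emph{regular} if it is $C^2$ when $m>0$, or absolutely continuous when $m=0$. By Lemma~\ref{lem:qv}, a polynomial with regular coefficients that vanishes along $z(t)$ has zero coefficients.

Let $m>0$. Lemma~\ref{lem:yosida}, the two equations and $z\in C^1$ give
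\[
\ub\in C^i([0,T];H^{3-i}),\qquad\phi\in C^i([0,T];H^{1-i}),\qquad0\le i\le3 .
\]
Thus $\la\phi,Y\ra$ is regular if $Y\in C^iH^{1-i}$ for $i\le2$. Likewise $\la\phi',Y\ra$ is regular if $Y\in C^iH^{2-i}$ for $i\le2$.

Let $m=0$. Then $\ub\in CH^3$, $\ub'\in L^2H^2$, $\phi\in L^2H^1$ and $\phi'\in L^2H^{-1}$. Thus $\la\phi,Y\ra$ is regular if $Y\in L^2H^1$ and $Y'\in L^2H^{-1}$.

All the coefficients below are regular by these criteria and the product rules in dimension at most 3.

\emph{Step 1: products.} Let $g\in\mathcal N\cap H^3$. Testing \eqref{eq:phi} with $g$ gives $\la\phi,Ag+3(\ub+Z)^2g\ra=0$. Separating the powers of $z$, we obtain
\begin{equation}\label{eq:b1}
q_iq_jg\in\mathcal N,\qquad\la\phi,\ub q_jg\ra=0,\qquad\la\phi,Ag+3\ub^2g\ra=0 .
\end{equation}
The first relation is the saturation rule of \cite{HM11,LL}.

Odd powers of $p$ lie in $H^3$, so by induction they lie in $\mathcal N$. Put
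\[
\Oc'=\{x\in\Oc:p(x)\ne0\},\qquad\mathcal S=\mathcal N\cap C_c^\infty(\Oc'),\qquad\mathcal A=\{k\in C^\infty(\Oc'):k\mathcal S\subset\mathcal S\}.
\]
By Weierstrass approximation, and because $p=0$ on $\partial\Oc$, we have $\chi(p^2)p\in\mathcal S$ for all $\chi\in C_c^\infty(0,\infty)$. The set $\mathcal A$ is an algebra containing $1$ and the $q_iq_j$. Polynomial approximation on the support of each $g\in\mathcal S$ shows that it also contains $|p|^{-1}$ and $p^{-2}$.

\emph{Step 2: the Laplacian.} Let $g\in\mathcal S$. Let $Y$ be either $pg\ub$ or $Ag+3g\ub^2$, so that $\la\phi,Y\ra=0$ by \eqref{eq:b1}. Write $Y_1$ and $Y_2$ for the first and second derivatives of $Y$ as a polynomial in $\ub$.

If $m>0$, we apply $m\partial_t^2$ to $\la\phi,Y\ra=0$ and obtain
\begin{align*}
0={}&\la\phi',Y+2mY'\ra-\la\phi,AY+(3u^2-a)Y\ra\\
&+\la\phi,\,mY_2\ub'^2+Y_1(-\ub'-Au+f(u))\ra .
\end{align*}
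If $m=0$, we apply $\partial_t$ and obtain
\[
0=\la\phi,AY+(3u^2-a)Y\ra+\la\phi,Y_1(-Au+f(u))\ra .
\]
Substitute $u=\ub+Z$, and put $\eta=-1$ if $m>0$ and $\eta=1$ if $m=0$. In both cases the result is
\begin{equation}\label{eq:b2}
0=r_0(t)+\big\la\phi,\ 3\eta(2\ub Z+Z^2)Y+Y_1\big(-AZ+aZ-3\ub^2Z-3\ub Z^2-Z^3\big)\big\ra .
\end{equation}
Here $r_0$ is regular. Indeed, $Y$ has compact support in $\Oc$ and the same regularity as $\ub$, so Step 0 applies to each term. The terms $AY$, $Y_1A\ub$ and $\la\phi',Y'\ra$ are the reason for assuming $U\in\Hc^3$.

For $Y=pg\ub$, the coefficient of $z_j$ in \eqref{eq:b2} gives
\[
\la\phi,\,(6\eta-3)\ub^2pq_jg-pg\,Aq_j\ra=0 .
\]
For $Y=Ag+3g\ub^2$, the coefficient of $z_1^2$ gives
\[
\la\phi,\,\eta p^2Ag+(3\eta-6)\ub^2p^2g\ra=0 .
\]
The last identity in \eqref{eq:b1}, applied to $pq_jg\in\mathcal S$, eliminates $\ub$ from both relations. Using $\eta^2=1$, we find that for every $g\in\mathcal S$,
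\begin{equation}\label{eq:b3}
(2\eta-1)A(pq_jg)+p(Aq_j)g\in\mathcal S,\qquad(2\eta-1)A(p^2g)+p^2Ag\in\mathcal S .
\end{equation}

Take $j=1$ and let $k_0=(Ap)/p$. Subtracting the two relations and multiplying by $p^{-2}$ gives $(A-k_0)g\in\mathcal S$. The first relation, with $p^{-2}g$ in place of $g$, gives $((2\eta-1)A+k_0)g\in\mathcal S$. The sum of these two elements is $2\eta Ag$. Therefore
\[
A\mathcal S\subset\mathcal S .
\]
Returning to \eqref{eq:b3}, we see that $p\,\Delta q_j\in\mathcal A$. Since $[[\Delta,k],k']=2\nabla k\cdot\nabla k'$, the algebra $\mathcal A$ is closed under $(k,k')\mapsto\nabla k\cdot\nabla k'$.

\emph{Step 3: separation.} The sign $s=p/|p|$ is locally constant on $\Oc'$. By Steps 1 and 2, $sq_j$ and $s\Delta q_j$ belong to $\mathcal A$. Hence $P[sq]\in\mathcal A$ for every $P$ in the countable family $\mathfrak P$ of Appendix~\ref{app:aux}. By Proposition~\ref{prop:rigid}, the continuous map $\iota=(P[sq])_{P\in\mathfrak P}$ is injective on an open set $\Oc''\subset\Oc'$ of full measure. As $\Oc''$ is $\sigma$-compact, $\iota$ is a Borel isomorphism from $\Oc''$ onto its image.

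Fix $t$ and $g=\chi(p^2)p$. The compactly supported signed measure $\phi(t)g\,dx$ annihilates all polynomials in the coordinates of $\iota$. By the Stone--Weierstrass theorem, its image under $\iota$ is zero. Hence $\phi(t)g=0$ a.e. Since $\chi$ is arbitrary, $\phi(t)=0$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:mix} and~\ref{thm:sharp}}\label{sec:proof}
We use the cost
\[
\mathsf d(U,\Ut)=1\wedge\big(N|U-\Ut|_0^\alpha\,V(U)V(\Ut)\big),\qquad V=V_\delta .
\]

\begin{proposition}\label{prop:harris}
Let Assumption~\ref{as:sym} hold. There are positive constants $\alpha\le1$, $\delta$, $N$, $T_*$, $K$, $\eta_*$, independent of $m$, such that $Q=P^m_{T_*}$ has the following properties.

1. $QV\le\frac18V+K$.

2. If $\mathsf d(U,\Ut)<1$, then $\W_{\mathsf d}(Q(U,\cdot),Q(\Ut,\cdot))\le\frac12\mathsf d(U,\Ut)$.

3. If $V(U)+V(\Ut)\le8K$, then $\W_{\mathsf d}(Q(U,\cdot),Q(\Ut,\cdot))\le1-\eta_*$.
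\end{proposition}

We postpone the proof to the end of this section.

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
\emph{Step 1: contraction.} We repeat the argument of \cite[Theorem 4.8]{HMS} in order to track the constants. Put $\Sigma=V(U)+V(\Ut)$ and $\tilde{\mathsf d}=\sqrt{\mathsf d\,(1+b\Sigma)}$, where $b>0$ is a small constant. By the Cauchy--Schwarz inequality,
\[
\W_{\tilde{\mathsf d}}\big(Q(U,\cdot),Q(\Ut,\cdot)\big)^2\le\W_{\mathsf d}\big(Q(U,\cdot),Q(\Ut,\cdot)\big)\,(1+2bK+b\Sigma/8).
\]
Consider the three cases $\{\mathsf d<1\}$, $\{\mathsf d=1,\Sigma>8K\}$ and $\{\mathsf d=1,\Sigma\le8K\}$. The right side is at most $\tilde{\mathsf d}(U,\Ut)^2$ times, respectively,
\[
\tfrac12(1+2bK),\qquad\frac{1+3bK}{1+8bK},\qquad(1-\eta_*)(1+3bK).
\]
All three factors are less than 1 for small $b$. By the convexity of the optimal cost \cite[Theorem 4.8]{V}, $Q$ contracts $\W_{\tilde{\mathsf d}}$ by a factor independent of $m$.

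\emph{Step 2: the energy norm.} Let $\mu$ and $\tilde\mu$ be initial laws under which $\Theta$ has mean at most $L$. By \eqref{eq:V}, the mean of $V$ is at most $C_L$ at all times $t\ge T_0$. Also $\tilde{\mathsf d}\ge c(1\wedge|U-\Ut|_0)$. So Step 1 provides couplings with $\E(1\wedge|U_t-\Ut_t|_0)\le C_Le^{-ct}$.

For any $\lambda\in(0,1]$, the decomposition \eqref{eq:split} gives
\[
1\wedge|U_t-\Ut_t|_1\le\lambda^{-1/2}\big(1\wedge|U_t-\Ut_t|_0\big)+C\lambda^{1/10}\big(n_\lambda(U_t)+n_\lambda(\Ut_t)\big).
\]
Since $n_\lambda(U)\le C(|U|_1/\lambda)^{1/10}$, \eqref{eq:ndelta} bounds the mean of the last term by $C_L(e^{-ct}+\lambda^{1/10})$. Taking $\lambda=e^{-ct}$, we get, with a new $c$,
\begin{equation}\label{eq:key}
\W_{\Hc^1}(\mu P_t^m,\tilde\mu P_t^m)\le C_Le^{-ct}.
\end{equation}

\emph{Step 3: the invariant measure.} For $U=0$, Corollary~\ref{cor:mom} gives $\sup_t\E\Theta(U_t)\le C$. By \eqref{eq:key}, $P_t^m(0,\cdot)$ is Cauchy as $t\to\infty$. Its limit $\nu^m$ is invariant by the Feller property, and $\int\Theta\,d\nu^m\le C$. The $\Hc^3$ moments follow from \eqref{eq:ndelta} with $U=0$, on letting $t\to\infty$ and then $\delta\to0$.

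For general $U$, \eqref{eq:Theta} shows that $\E\Theta(U_s)\le C$ at the time $s=C\log(2+|U|_1)$. So the left side of \eqref{eq:mix} is at most $Ce^{-c(t-s)}$. This follows from \eqref{eq:key} for $t\ge s$, and it is trivial for $t\le s$. Decreasing $c$ gives \eqref{eq:mix}, which implies uniqueness.

\emph{Step 4: densities.} Since $\nu^m(\Hc^3)=1$, it suffices to show that $P_N\pi_1\Phi_1^m(U,w)$ has a density for each $U\in\Hc^3$. Fix an orthonormal basis of the Cameron--Martin space consisting of controls. By Proposition~\ref{prop:dense}, for almost every $w$ the Jacobian of this map with respect to some $N$ of the basis directions is nonzero. There are countably many such $N$-tuples. For each one, condition on the complementary part of $w$ and apply the inverse function theorem. This shows that the preimage of a Lebesgue null set is null.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
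Statement 1 implies Assumption~\ref{as:sym} by Lemma~\ref{lem:global}, and hence statement 2. Statement 2 clearly implies statement 3.

Suppose that $\sigma$ is a symmetry with sign $\epsilon$. The solution starting from $0$ stays in the proper closed subspace $\{U:U\circ\sigma=\epsilon U\}$. Its laws are tight in $\Hc^1$, by \eqref{eq:ndelta} with $\delta\to0$. The Krylov--Bogoliubov procedure gives an invariant measure on this subspace. If $P_NH$ is a sum of whole eigenspaces and $N$ is large, then $P_Nu$ lies in a proper subspace of $P_NH$. So statement 3 fails for every $m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:harris}]
The parameters are chosen in the order $\alpha,T,R,\mathcal K,\delta,N,T_*$. This is possible because the constants of Corollary~\ref{cor:weight} do not depend on $\delta$. Put
\[
\varkappa(U)=V(U)^{-1}\big\|\Gamma_T(U,w)^\alpha V(U_T)\big\|_{L^4(\Omega)}.
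\]
By Corollary~\ref{cor:weight}, for $T\ge T_0$ we have $\|V(U_T)\|_{L^2(\Omega)}\le C_1V(U)$ and
\[
\varkappa(U)\le C_1^2e^{C_1\alpha T}\Theta(U)^{-1/4}\Big(e^{-c_1T}+\frac1{1+n_\delta(U)}\Big)\le\bar\varkappa:=2C_1^2e^{C_1\alpha T}.
\]
If $V(U)>R\ge1$, then $\Theta(U)$ or $1+n_\delta(U)$ exceeds $R^{1/2}$, so $\varkappa(U)\le\bar\varkappa(e^{-c_1T}+R^{-1/8})$.

Take $\alpha=\min(1,\alpha_0,c_1/(4C_1))$. Choose $T$, and then $R$, so large that
\[
(2C_0e^{-c_0T})^\alpha C_1^2\le\tfrac18,\qquad\bar\varkappa^2(e^{-c_1T}+R^{-1/8})\le\tfrac12,\qquad C_1e^{-c_1T}\le\tfrac1{16}.
\]
By the last condition and \eqref{eq:V}, there is $K$ such that $P_t^mV\le\frac18V+K$ for all $t\ge T$. Choose a compact set $\mathcal K\subset\Omega_T$ with $\bar\varkappa^2\P(\mathcal K^c)^{1/2}\le\frac18$. Let $\delta,r,\Lambda$ be given by Proposition~\ref{prop:shift}.

We first prove part 2 for $P_T^m$. Let $0<\mathsf d(U,\Ut)<1$ and $\eps=|U-\Ut|_0$. Then $\eps\le N^{-1/\alpha}\le r$ if $N$ is large. If $V(U)$ or $V(\Ut)$ exceeds $R$, we use the same noise for both solutions. Lemma~\ref{lem:growth} gives
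\[
\E\,\mathsf d(U_T,\Ut_T)\le\varkappa(U)\varkappa(\Ut)\,\mathsf d(U,\Ut)\le\tfrac12\mathsf d(U,\Ut).
\]

Suppose now that both weights are at most $R$. Cover $\mathcal K$ by finitely many balls of radius $r/2$ with centers $w^1,\dots,w^l\in\mathcal K$. Choose Lipschitz functions $\chi_0,\dots,\chi_l\ge0$ on path space, with sum 1, such that $\chi_0=0$ on $\mathcal K$ and, for $i\ge1$, $\chi_i$ is supported within distance $r$ of $w^i$. These choices do not depend on $m,U,\Ut$. Let $h_0=0$, and let $h_i$ be the control that Proposition~\ref{prop:shift} assigns to $w^i$.

Given $w$, draw an index $I$ with probabilities $\chi_i(w)$. For any measurable $G$ with $|G|\le1$,
\begin{align*}
|\E G(w+h_I)-\E G(w)|&\le\sum_i\Big(\mathrm{Lip}(\chi_i)|h_i|_\infty+\big|\E(\chi_iG)(w+h_i)-\E(\chi_iG)(w)\big|\Big)\\
&\le C_*\eps,
\end{align*}
by the Cameron--Martin formula. Here $C_*$ does not depend on $m,U,\Ut,N$. So there is a Brownian motion $\tilde w$ with $\P(\tilde w\neq w+h_I)\le C_*\eps$.

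Drive the two solutions by $w$ and $\tilde w$. On the event $\{\tilde w=w+h_I\}$, use \eqref{eq:shift} if $I\ge1$ and Lemma~\ref{lem:growth} if $I=0$. Since $\P(I=0)\le\P(\mathcal K^c)$, H\"older's inequality gives
\[
\E\,\mathsf d(U_T,\Ut_T)\le C_*\eps+\Big((2C_0e^{-c_0T})^\alpha C_1^2+\bar\varkappa^2\P(\mathcal K^c)^{1/2}\Big)\mathsf d(U,\Ut).
\]
This is at most $\frac12\mathsf d(U,\Ut)$ once $N\ge4C_*$.

Because $\mathsf d\le1$, it follows that $P_T^m$ never increases $\W_{\mathsf d}$. So parts 1 and 2 hold whenever $T_*$ is a positive multiple of $T$.

Finally, $\delta$ and $N$ are now fixed. Hence there is $\eps_0>0$, independent of $m$, such that $\mathsf d\le\frac12$ on pairs of states of $\Hc^1$ norm at most $\eps_0$. The set $\{V\le8K\}$ is bounded in $\Hc^1$ uniformly in $m$. Part 3 follows from Proposition~\ref{prop:irr}, using independent noises and a large multiple $T_*$ of $T$.
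\end{proof}

\section{Small mass limit}\label{sec:mass}

We combine \eqref{eq:mix} with the following estimate.

\begin{proposition}\label{prop:finite}
Let $|U|_1\le R$ and $m\in(0,1]$. Let $u^m$ and $u^0$ be the solutions starting from $U$ and driven by the same noise. Then $\E\|u^m(t)-u^0(t)\|\le C_Re^{C_2t}m^{1/4}$, where $C_2>0$ does not depend on $R$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
Let $t_m=(8C_2)^{-1}\log(1/m)$. For $t\le t_m$, Proposition~\ref{prop:finite} bounds the distance between the two laws by $C_Rm^{1/8}$. For $t\ge t_m$, \eqref{eq:mix} shows that each law lies within $C_Re^{-ct_m}$ of its value at time $t_m$. This proves the second estimate, with $\theta=\min(\frac18,\frac c{8C_2})$. The first follows by taking $U=0$ and letting $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Put $\rho=u^m-u^0$, $v=\partial_tu^m$ and $b=(u^m)^2+u^mu^0+(u^0)^2\ge0$. Then $(\rho+mv)'+A\rho=(a-b)\rho$. Let $g$ solve $g'+Ag=mAv$ with $g(0)=mv(0)$. The energy estimate in $H^{-1}$ gives
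\[
\|g(t)\|_{-1}^2+\int_0^t\|g\|^2ds\le Cm\Big(\Ec(U)+\int_0^t\Ec(U_s)\,ds\Big).
\]
The same bound holds for $\int_0^t\|y\|^2ds$, where $y=g-mv$.

The function $r=\rho-y$ solves $r'+Ar=(a-b)(r+y)$ with $r(0)=0$. Since $b\ge0$,
\[
\tfrac d{dt}\|r\|^2\le C\|r\|^2+C(1+\|b\|_{L^3}^2)\|y\|^2 .
\]
By \eqref{eq:m4}, the moments of $\sup_{[0,t]}\|b\|_{L^3}$ and of $\int_0^t\Ec(U_s)\,ds$ grow at most polynomially in $t$. Gronwall's inequality and $\rho=r+g-mv$ therefore give $\E\|\rho(t)\|_{-1}\le C_Re^{Ct}\sqrt m$. Interpolating with $\E\|\rho(t)\|_1\le C_R$ completes the proof.
\end{proof}

\appendix

\section{The linear equation}\label{app:lin}

Let $L_m\rho=G$ and $[\rho](0)=\xi$. When $G=0$ we write $[\rho](t)=S_m(t)\xi$. As in \cite{N}, put
\begin{equation}\label{eq:Psi}
\Psi(\rho)=m\|\rho\|_1^2+m^2\|\rho'\|^2+m\la\rho,\rho'\ra+\tfrac12\|\rho\|^2 .
\end{equation}
This is comparable to $m\|\rho\|_1^2+m^2\|\rho'\|^2+\|\rho\|^2$, and
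\begin{equation}\label{eq:Psi'}
\Psi(\rho)'=-\|\rho\|_1^2-m\|\rho'\|^2+\la G,\rho+2m\rho'\ra .
\end{equation}
We also use duality. Let $b\in L^\infty L^3$, and let $\rho$ and $\phi$ be finite-energy solutions of $L_m\rho+(b-a)\rho=G$ and
\begin{equation}\label{eq:adj}
m\phi''-\phi'+A\phi+(b-a)\phi=0 .
\end{equation}
For $m=0$ it is enough that $\phi(T)\in H$. Then
\begin{equation}\label{eq:dual}
\tfrac d{dt}\big(\la\rho,\phi-m\phi'\ra+m\la\rho',\phi\ra\big)=\la G,\phi\ra .
\end{equation}

\begin{lemma}\label{lem:lin}
The following statements hold with constants independent of $m\in[0,M]$.

1. If $\xi\in\Hc^s$ and $G\in L^2H^{s-1}$, then $[\rho]\in C([0,T];\Hc^s)$. For a Hilbert norm $|\cdot|_{s,*}$ uniformly equivalent to $|\cdot|_s$,
\[
\tfrac d{dt}|[\rho]|_{s,*}^2+c\,|[\rho]|_{s,*}^2+c\,\|\rho'\|_{s-1}^2\le C\|G\|_{s-1}^2 .
\]
In particular, $|S_m(t)\xi|_s\le C_0e^{-c_0t}|\xi|_s$.

2. On $[0,1]$, $\|\rho\|_{L^4L^{20/3}}\le C(|\xi|_1+\|G\|_{L^\infty H})$.

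3. Let $m_k\to m$, let $\xi_k\rightharpoonup\xi$ in $\Hc^s$, and let $G_k\rightharpoonup G$ weakly-$*$ in $L^\infty H^{s-1}$. Then $\rho_k(t)\rightharpoonup\rho(t)$ in $H^s$ for every $t$. If in addition $\sup_k\|(I-P_N)G_k\|_{L^2H^{s-1}}\to0$ as $N\to\infty$, then
\[
[\rho_k](T)-S_{m_k}(T)\xi_k\to[\rho](T)-S_m(T)\xi\quad\text{in }\Hc^s .
\]
\end{lemma}

\begin{proof}
1. With $\mu=1/(2M)$, set
\[
|(\rho,\vartheta)|_{s,*}^2=|(\rho,\vartheta)|_s^2+\mu\big(2\sqrt m\la\rho,\vartheta\ra_{s-1}+\|\rho\|_{s-1}^2\big).
\]
This is at least $\frac12|(\rho,\vartheta)|_s^2$. Its derivative along $[\rho]$ equals
\[
-2(1-\mu m)\|\rho'\|_{s-1}^2-2\mu\|\rho\|_s^2+2\la G,\rho'+\mu\rho\ra_{s-1},
\]
and Young's inequality gives the estimate. Existence and continuity follow by spectral truncation.

2. Let $X=|\xi|_1+\|G\|_{L^\infty H}$. Split $\rho=\rho_l+\rho_h$ according to whether the eigenvalue of $A$ is at most $1/m$ or larger. For $m=0$ we have $\rho_h=0$. By part 1, both pieces are $O(X)$ in $L^\infty H^1$. From \eqref{eq:Psi'},
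\[
\int_0^1\|\rho\|_1^2\,dt\le C\Psi(\rho)(0)+C\int_0^1\big(\|G\|_{-1}^2+m\|G\|^2\big)dt .
\]
Applied to $A^{1/2}\rho_l$, this gives $\|\rho_l\|_{L^2H^2}\le CX$. So $\rho_l$ is $O(X)$ in $L^4H^{3/2}\subset L^4L^{20/3}$. Applied to $\rho_h$, it gives $\|\rho_h\|_{L^2H^1}\le C\sqrt m\,X$, and hence $\|\rho_h\|_{L^4L^6}\le Cm^{1/4}X$.

We now use the Strichartz estimate of \cite{BLP,BSS}. On a smooth bounded domain in $\R^3$, solutions of $y_{ss}+Ay=g$ on $[0,1]$ satisfy
\[
\|y\|_{L^5L^{10}}\le C\big(\|y(0)\|_1+\|y_s(0)\|+\|g\|_{L^1H}\big).
\]
For $d=2$ this follows from the energy estimate and Sobolev embedding. In the time variable $s=t/\sqrt m$, the function $\rho_h$ solves this equation with $g=G_h-m^{-1/2}\partial_s\rho_h$, and $\|g\|\le Cm^{-1/2}X$. Extending $G$ by zero and summing over unit intervals in $s$, we get $\|\rho_h\|_{L^5(0,1;L^{10})}\le Cm^{-1/2}X$. Therefore
\[
\|\rho_h\|_{L^4L^{20/3}}\le\|\rho_h\|_{L^4L^6}^{3/4}\|\rho_h\|_{L^4L^{10}}^{1/4}\le Cm^{1/16}X .
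\]

3. By part 1 it suffices to treat a single mode, $m_k\rho_k''+\rho_k'+\lambda\rho_k=G_k$. If $m>0$, the claim follows from the variation of constants formula.

Let $m=0$. Part 1 bounds $\rho_k'$ in $L^2$ and $\sqrt{m_k}\rho_k'$ in $L^\infty$. So $\rho_k$ is precompact in $C[0,T]$, and the integrated equation identifies its limit. For zero initial data we also have $|\rho_k'|\le\sup|G_k-\lambda\rho_k|$, so that $\sqrt{m_k}\rho_k'(T)\to0$.
\end{proof}

\section{Auxiliary results}\label{app:aux}

Let $\Omega_T$ be the set of continuous paths starting at $0$ whose quadratic covariations along the dyadic partitions of $[0,T]$ equal $\delta_{ij}t$ at every dyadic point $t$. It has full Wiener measure. The next lemma is a form of the quadratic variation argument of \cite{MP,BM}. It is pathwise, so no adaptedness is involved.

\begin{lemma}\label{lem:qv}
Let $w\in\Omega_T$. Let $R(t,\cdot)$ be a polynomial on $\R^n$ of bounded degree, whose coefficients are $C^2$ in $t$ if $m>0$ and absolutely continuous if $m=0$. If $R(t,z(t))=0$ on $[0,T]$, then all the coefficients vanish.
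\end{lemma}

\begin{proof}
By induction on the degree, it suffices to prove that $\nabla R(t,z(t))=0$.

Let $m=0$, so that $z=w$. The increment of $R(t,w(t))$ over a dyadic interval equals $\nabla R\cdot\Delta w+o(|\Delta w|)$, plus a term bounded by a constant times the increments of the coefficients. The squares of the latter sum to $o(1)$. So the quadratic variation of $R(t,w(t))$ is $\int_0^T|\nabla R(t,w(t))|^2dt$, and this must vanish.

Let $m>0$. Differentiation gives $m\,\partial_tR(t,z)+\nabla R(t,z)\cdot(w-z)=0$. This expression is affine in $w$, with absolutely continuous coefficients. The previous case gives $\nabla R(t,z(t))=0$.
\end{proof}

Let $\mathfrak P$ be the smallest family of differential expressions in $q$ that contains all $q_j$ and $\Delta q_j$ and is closed under $(P,P')\mapsto\nabla P\cdot\nabla P'$. It is countable, and each of its members is homogeneous in $q$.

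\begin{proposition}\label{prop:rigid}
Let Assumption~\ref{as:sym} hold. There is an open set $\Oc_*\subset\Oc$ of full measure with the following property. If $x,y\in\Oc_*$, $\epsilon\in\{\pm1\}$, and $P[q](y)=P[\epsilon q](x)$ for all $P\in\mathfrak P$, then $x=y$.
\end{proposition}

\begin{proof}
Let $\ell$ be the largest dimension of $\mathrm{span}\{\nabla P[q](x):P\in\mathfrak P\}$ over $x\in\Oc$, and let $\Oc_*$ be the set where it is attained. By analyticity, $\Oc_*$ is open and has full measure. Since $q_1$ is not constant, $\ell\ge1$.

\emph{Step 1: the case $\ell=d$.} Choose $P_1,\dots,P_d$ such that $g=(P_i[\epsilon q])_i$ is a coordinate system near $x$. Let $\tilde g=(P_i[q])_i$. Then $\tilde g(y)=g(x)$. The Gram matrix $g^{ij}=\nabla g_i\cdot\nabla g_j$ at $x$ equals that of $\tilde g$ at $y$, so $\tilde g$ is a coordinate system near $y$.

We have $\partial/\partial g_i=\sum_jg_{ij}\nabla g_j\cdot\nabla$, where $(g_{ij})$ is the inverse of the Gram matrix. Hence every coordinate derivative of a member of $\mathfrak P$ is a universal rational function of members of $\mathfrak P$, whose denominator is a power of $\det(g^{ij})$. So the analytic functions $P[\epsilon q]\circ g^{-1}$ and $P[q]\circ\tilde g^{-1}$ have the same Taylor series at $g(x)$.

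With $\sigma=\tilde g^{-1}\circ g$, we conclude that $P[q]\circ\sigma=P[\epsilon q]$ near $x$ for all $P$. In particular the Gram matrices correspond, so $\sigma$ is the restriction of a Euclidean isometry, and $q\circ\sigma=\epsilon q$ near $x$. By Assumption~\ref{as:sym}, $\sigma=\mathrm{id}$, so $x=y$.

It remains to exclude $\ell<d$. In that case we find, on some ball, a nonzero Killing field $K$ with $K\cdot\nabla q_j=0$ for all $j$. Its flow at small times gives local symmetries, which is a contradiction.

We work in a small ball, shrunk as needed, on which $\nabla q_1\neq0$ and $\ell$ members $g_1,\dots,g_\ell$ of the family have independent gradients. Call a function \emph{basic} if it is a function of $g=(g_1,\dots,g_\ell)$. All the $P[q]$ are basic. In particular the Gram matrix is basic, so $g$ is a Riemannian submersion for a suitable metric on its image.

\emph{Step 2: the case $\ell=1$.} Here $|\nabla q_1|^2$, $\Delta q_1$ and all the $q_j$ are functions of $q_1$. The theorem of Levi-Civita and Segre on isoparametric functions (see \cite[Chapter 3]{CR}) states that the level sets of such a function are pieces of parallel hyperplanes, concentric spheres or coaxial circular cylinders. A translation or a rotation provides $K$.

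\emph{Step 3: the case $\ell=2$, $d=3$.} The first alternative below is that of Gromoll and Grove \cite{GG}; we include the computation. Let $e$ be a unit field tangent to the fibers of $g$, and put $\kappa=\nabla_ee$. Vectors orthogonal to $e$ are called horizontal. Since $g$ is a Riemannian submersion, $X\mapsto\nabla_Xe$ is skew on horizontal vectors. So there is a function $\omega$ with
\[
\nabla_Ye=\omega\,e\times Y+(Y\cdot e)\kappa\qquad\text{for all }Y .
\]
If $\kappa=-\nabla\log\lambda$ for some $\lambda>0$, then
\[
\nabla_Y(\lambda e)=\lambda\big(\omega\,e\times Y+(Y\cdot e)\kappa-(Y\cdot\kappa)e\big)
\]
is a skew map of $Y$, and $K=\lambda e$ is the required field. So we are done whenever $\kappa$ is a gradient.

By flatness, the expression
\begin{equation}\label{eq:e2}
\nabla^2_{Y,Y'}e=(\nabla_Y\omega)\,e\times Y'+\omega(\nabla_Ye)\times Y'+(Y'\cdot\nabla_Ye)\kappa+(Y'\cdot e)\nabla_Y\kappa
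\end{equation}
is symmetric in $Y$ and $Y'$. Taking them horizontal and orthonormal shows that the horizontal part of $\nabla\omega$ is $2\omega\kappa$. By O'Neill's formula \cite{O}, the Gaussian curvature of the base is $3\omega^2$, so $\omega$ is basic. Thus $\nabla\omega=2\omega\kappa$. If $\omega\ne0$ somewhere, then $\kappa=\frac12\nabla\log|\omega|$ near that point, and we are done.

Assume that $\omega\equiv0$. Symmetry of \eqref{eq:e2} for the pair $(X,e)$, with $X$ horizontal, gives $\nabla_X\kappa=(X\cdot\kappa)\kappa$. Let $\tau$ be the horizontal part of $\nabla_e\kappa$. Then
\begin{equation}\label{eq:kappa}
\nabla_Y\kappa=(Y\cdot\kappa)\kappa+(Y\cdot e)(\tau-|\kappa|^2e)\qquad\text{for all }Y .
\end{equation}
If $\tau\equiv0$, then $\nabla\kappa$ is symmetric, so $\kappa$ is a gradient. We may therefore assume that $\tau\ne0$ on the ball. Differentiating \eqref{eq:kappa} and using $\nabla^2_{X,e}\kappa=\nabla^2_{e,X}\kappa$, we obtain
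\begin{equation}\label{eq:tau}
\nabla_X\tau=(X\cdot\tau)\kappa+2(X\cdot\kappa)\tau\qquad\text{for horizontal }X .
\end{equation}

Differentiating $e\cdot\nabla q_j=0$ gives
\begin{equation}\label{eq:hess}
\nabla^2q_j(e,Y)=-(\kappa\cdot\nabla q_j)(e\cdot Y).
\end{equation}
The horizontal trace of $\nabla^2q_j$ is the Laplacian of $q_j$ on the base, so it is basic. Since $\Delta q_j$ is basic, so is $\kappa\cdot\nabla q_j$. Differentiating the latter along $e$ gives $\tau\cdot\nabla q_j=0$. Hence $e$ and $\tau$ span the tangent planes of the level surfaces of $q_1$, and all the $q_j$ are constant on these surfaces.

Differentiating $\tau\cdot\nabla q_1=0$, and using \eqref{eq:tau} and \eqref{eq:hess}, we get
\[
\nabla^2q_1(\tau,Y)=-(\kappa\cdot\nabla q_1)(\tau\cdot Y)\qquad\text{for all }Y .
\]
Together with \eqref{eq:hess}, this says that the level surfaces are totally umbilic and that $|\nabla q_1|$ is constant on each of them. They are therefore pieces of parallel planes or concentric spheres, and we conclude as in Step 2.
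\end{proof}

\begin{lemma}\label{lem:global}
Under either hypothesis of Theorem~\ref{thm:sharp}, every local symmetry is a symmetry.
\end{lemma}

\begin{proof}
By analyticity, $q\circ\sigma=\epsilon q$ on a whole component $B$ of $\Oc\cap\sigma^{-1}\Oc$. Suppose that there is a point $x\in\partial B\cap\Oc$. Then $\sigma x\in\partial\Oc$. Choose a neighborhood of $x$ in $\Oc$ whose intersection with $\sigma^{-1}\Oc$ is connected. This intersection lies in $B$. By continuity and the boundary condition, $q$ vanishes on an open piece $\Sigma\subset\Oc$ of the smooth hypersurface $\sigma^{-1}\partial\Oc$. This contradicts the first hypothesis.

It also contradicts the second. Since $q_1$ is analytic and nonzero, there is a least order $k\ge1$ such that some derivative of $q_1$ of order $k$ does not vanish identically on $\Sigma$. Then some derivative of order $k-1$ vanishes on $\Sigma$ and has nonzero gradient at a point of $\Sigma$. Near that point $\Sigma$ is an analytic hypersurface, and so is its image in $\partial\Oc$.

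Hence $B=\Oc$, that is, $\sigma\Oc\subset\Oc$. The same argument applied to $\sigma^{-1}$ gives equality.
\end{proof}

\end{document}
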